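\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Algebraic power series in characteristic zero]{The Skolem--Mahler--Lech theorem for algebraic power series in characteristic zero}
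\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f(t)=\sum a(n)t^n$ be an algebraic power series over a field of characteristic $0$. We prove that the integers $n$ with $a(n)=0$ form a finite set together with finitely many arithmetic progressions. This answers a question of Rubel for all algebraic functions. More strongly, if the coefficients are algebraic numbers and $f$ is nondegenerate, then $|a(n)|^{1/n}$ converges to the inverse of the radius of convergence. The proof rests on a subspace theorem for periods of $1$-motives in which congruences, expressed through the Cartier operator, are imposed at a growing set of primes.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The theorem of Skolem, Mahler and Lech tells us where a linear recurrence sequence can vanish. Such sequences are the coefficient sequences of rational power series, so we attach to any series $f(t)=\sum a(n)t^n$ the set
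\[
\mathcal Z(f):=\{n\in\mathbb N\mid a(n)=0\}.
\]
Call a subset of $\mathbb N$ \emph{periodic} if it differs by a finite set from a finite union of arithmetic progressions.

\begin{thm}[Skolem--Mahler--Lech]\label{thm:SML}
If $f$ is a rational power series over a field of characteristic $0$, then $\mathcal Z(f)$ is periodic.
\end{thm}

Skolem treated rational coefficients, Mahler algebraic ones, and Lech \cite{Lech} the general case. In characteristic $p$ the statement is false, and Derksen \cite{Der} found that finite automata provide the right substitute. His theorem was then extended from rational to algebraic series \cite{AB}.

\begin{thm}[Adamczewski--Bell]\label{thm:AB}
If $f$ is an algebraic power series, in any number of variables, over a field of characteristic $p>0$, then its vanishing coefficients are indexed by a $p$-automatic set.
\end{thm}

In characteristic $0$, the step from rational to algebraic series has remained open. Rubel \cite[Problem 16]{Ru} asked more generally whether Theorem \ref{thm:SML} holds for all series satisfying a linear differential equation with polynomial coefficients. B\'ezivin \cite{Bez} and Methfessel \cite{Me} proved this up to a set of density zero. Bell, Burris and Yeats \cite{BBY} removed the exceptional set when the recurrence for $a(n)$ has constant extreme coefficients, and Wibmer \cite{Wi} showed that the question is equivalent to a case of the dynamical Mordell--Lang conjecture. The series $(1-2xt+t^2)^{-1/2}$, whose coefficients are the Legendre polynomials, was understood only recently, by methods specific to those polynomials \cite{Deng,KM}.

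Our main result settles the question for algebraic series.

\begin{thm}\label{thm:main}
Let $K$ be a field of characteristic $0$ and let $f\in K[[t]]$ be algebraic over $K(t)$. Then $\mathcal Z(f)$ is periodic.
\end{thm}

We deduce it from a statement about growth. A \emph{singularity} of an algebraic series $f\in\C[[t]]$ is a nonzero complex number above which some branch of $f$ is ramified or has a pole. We say that $f$ is \emph{nondegenerate} if it is not a polynomial and no quotient of two distinct singularities is a root of unity. Let $\rho(f)$ denote the radius of convergence.

\begin{thm}\label{thm:growth}
Let $f=\sum a(n)t^n\in\overline{\Q}[[t]]$ be algebraic and nondegenerate. Then
\[
\lim_{n\to\infty}|a(n)|^{1/n}=1/\rho(f).
\]
\end{thm}

Some comments are in order.

\begin{itemize}
\item[$\bullet$] Nothing is assumed about the genus of $f$, the nature or the number of its dominant singularities, or the order of the recurrence satisfied by $a(n)$.

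\item[$\bullet$] For rational $f$, Theorem \ref{thm:growth} is the growth theorem of Evertse \cite{Ev84} and of van der Poorten and Schlickewei \cite{PS}. It is ineffective, as their proofs are.

\item[$\bullet$] Unlike Theorem \ref{thm:AB}, Theorem \ref{thm:main} has no direct analogue in several variables, even for rational series \cite[Section 1]{AB}. It does control bivariate rational series along lines (Corollary \ref{cor:lines}).
\end{itemize}

Here is the idea of the proof. The number $a(n)$ is a residue of the form $t^{-n}f\,dt/t$ on a curve. The classes of these forms lie in a fixed de Rham cohomology group, where they satisfy a condition at every place. At finitely many places these are inequalities involving complex or $p$-adic periods. At the primes up to a multiple of $n$ they are congruences given by the Cartier operator, which is also the main tool of \cite{AB}. Together they define an adelic convex body, and if $a(n)$ is too small the class lies in a body of exponentially small volume. We exclude this by a subspace theorem, Theorem \ref{thm:sub}. Its essential feature is that it takes the growing set of primes into account without loss.

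The proof of Theorem \ref{thm:sub} builds on the method introduced by OpenAI \cite{OA} to show that $\pi$ has irrationality exponent $2$, and applied to linear forms in logarithms by Chudnovsky \cite{Ch}. From \cite{OA} we take the use of additive variables with separated weights, the truncation of primitives, and the passage from an inequality for curves to an interpolation theorem. Counting dependent rows at finite places, as we do in Section \ref{sec:sub}, was used for $\pi$ in \cite{Pib,Yu}. We use these ideas but none of the results of these preprints.

The paper is organized as follows. Section \ref{sec:app} derives Theorem \ref{thm:main} and two corollaries from Theorem \ref{thm:growth}. Section \ref{sec:back} contains background on $1$-motives and the statement of the subspace theorem. Section \ref{sec:height} deals with recurrences of small height. Theorem \ref{thm:growth} is proved in Section \ref{sec:main}, and the subspace theorem in Sections \ref{sec:int} and \ref{sec:sub}. Section \ref{sec:end} indicates what remains open.

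\section{Growth and vanishing of coefficients}\label{sec:app}

For $0\le b<q$ put $f_{q,b}(t):=\sum a(qn+b)t^n$. Then
\begin{equation}\label{eq:section}
t^bf_{q,b}(t^q)=\frac1q\sum_{\zeta^q=1}\zeta^{-b}f(\zeta t).
\end{equation}
Hence, if $f$ is algebraic, so is $f_{q,b}$, and its singularities are $q$th powers of singularities of $f$.

\begin{lem}\label{lem:limsup}
If $f$ is nondegenerate, then $\rho(f)$ is finite and $\limsup|a(n)|^{1/n}=1/\rho(f)$ along every arithmetic progression.
\end{lem}

\begin{proof}
An entire algebraic function is a polynomial, so $f$ has a singular point on its circle of convergence. This point is regular for $f(\zeta t)$ when $\zeta\ne1$. It is therefore singular for the sum \eqref{eq:section}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} from Theorem \ref{thm:growth}]
Let $P(t,y)$ be the minimal polynomial of $f$, and let $\rho_i$ be the nonzero roots of the product $d(t)$ of its discriminant and its leading coefficient. Choose $q$ so that $(\rho_i/\rho_j)^q=1$ whenever $\rho_i/\rho_j$ is a root of unity. It is enough to show that $\mathcal Z(f_{q,b})$ is finite if $f_{q,b}$ is not a polynomial.

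Let $Q(t,y)$ be the minimal polynomial of $f_{q,b}$. By Eisenstein's theorem, some finitely generated $\Q$-algebra $A\subset\overline K$ contains all the $a(n)$, the $\rho_i^{\pm1}$, and the coefficients of $P$ and $Q$. We invert in $A$ the leading coefficient of $d$, a nonzero coefficient of $Q$, and a nonzero coefficient of $f_{q,b}$ of index larger than $\deg_tQ$. A polynomial root of a nonzero specialization of $Q$ has degree at most $\deg_tQ$. So no homomorphism $A\to\overline\Q$ turns $f_{q,b}$ into a polynomial.

By Noether normalization, the homomorphisms whose image has degree at most a suitable constant are Zariski dense. There are only finitely many roots of unity of bounded degree. We can thus choose a homomorphism under which no further quotient $\rho_i/\rho_j$ becomes a root of unity. The image of $f_{q,b}$ is then nondegenerate. By Theorem \ref{thm:growth} it has finitely many vanishing coefficients, and so has $f_{q,b}$.
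\end{proof}

\begin{cor}\label{cor:lines}
Let $\sum a(i,j)x^iy^j$ be a rational power series over a field of characteristic $0$, and let $i_0,j_0,u,v\in\mathbb N$. Then $\{n\mid a(i_0+un,j_0+vn)=0\}$ is periodic.
\end{cor}

\begin{proof}
The series $\sum a(i_0+ui,j_0+vj)x^iy^j$ is rational, so its diagonal is algebraic \cite{Fur}.
\end{proof}

\begin{cor}
Let $x=\cos\vartheta$ be algebraic, with $\vartheta/\pi$ real and irrational. For every $\eps>0$, the Legendre polynomials satisfy $|P_n(x)|>e^{-\eps n}$ for all large $n$.
\end{cor}

\begin{proof}
The singularities of $(1-2xt+t^2)^{-1/2}$ are $e^{\pm i\vartheta}$.
\end{proof}

\section{Background on $1$-motives}\label{sec:back}

From now on $K$ is a number field, which we enlarge when convenient. For a place $v$, the absolute value $|\cdot|_v$ extends the usual one on $\Q$, and $d_v:=[K_v:\Q_v]/[K:\Q]$. For finite $v$ we write $p$ for the residue characteristic and denote reduction by a bar. Analytic spaces over $\C_v$ are then taken in the sense of Berkovich.

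\subsection{De Rham pairs}

We use a $1$-motive only through its universal vector extension \cite[Section 10]{Del}, and only through the following property.

\begin{defn}
A \emph{de Rham pair} $(E,Y)$ consists of a connected commutative algebraic group $E$ over $K$ and a finitely generated subgroup $Y\subset E(K)$ such that, for every complex embedding of $K$, the group $T:=\exp^{-1}(Y)$ is generated by a $\C$-basis of $\Lie E$.
\end{defn}

The group $E$ is an extension of a semi-abelian variety $G$ by a vector group $U$. Put $r:=\dim E$, and let $V:=(\Lie E)^*$ be the space of invariant forms. Writing $\beta(G)$ for the first Betti number of $G$, we have $r=\rk Y+\beta(G)$.

A connected algebraic subgroup $N$ of $E_{\overline K}$ is \emph{special} if every homomorphism $N\to\Ga$ that vanishes on $N\cap Y$ is zero. An invariant form without periods is the differential of a homomorphism to $\Ga$. Hence $N$ is special if and only if $\Lie N$ is spanned by elements of $T$. In that case $E/N$, with the image of $Y$, is again a de Rham pair, and its special subgroups have special preimages.

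Fix a basis $y_1,\dots,y_a$ of a free subgroup of finite index in $Y$. For a prime $\ell$, put
\[
\Gamma_\ell:=\Big\{x\in E(\overline K)\ \Big|\ \ell x=\sum j_ky_k\text{ with integers }0\le j_k<\ell\Big\}.
\]
This set has $\ell^r$ elements. By the theory of canonical heights, its image in $G$ has height bounded independently of $\ell$.

\subsection{Admissible subspaces}

Fix a place $v$, and let $\ell$ run through the primes with $v\nmid\ell$.

\begin{defn}\label{def:adm}
A subspace $F\subset V\otimes\C_v$ is \emph{admissible} if there are an analytic group $\cU$, a homomorphism $\cU\to E^\an$ which is a local isomorphism, and a compact set $\cK\subset\cU$, with the following properties.
\begin{itemize}
\item[(i)] Each $\eta\in F$ is the differential of an analytic homomorphism $\phi_\eta:\cU\to\Ga$ that vanishes on $\cK$.
\item[(ii)] The set $\Gamma_\ell$ is covered by $O(\ell^{\dim F})$ translates of the image of $\cK$.
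\end{itemize}
\end{defn}

\begin{lem}\label{lem:adm}
The following statements hold.
\begin{itemize}
\item[\rm(i)] The union of the $\Gamma_\ell$ is relatively compact in $E^\an$. In particular, $0$ is admissible.
\item[\rm(ii)] If $v$ is archimedean, the annihilator of any subgroup of $T$ is admissible.
\item[\rm(iii)] Let $\iota$ be a morphism from a smooth curve to $E$, let $\Omega$ be an analytic open subset of the curve, and let $\Sigma'\subset\Omega$ be a finite set that meets every component of $\Omega$ and satisfies $\iota(\Sigma')\subset Y$. Let $F$ consist of the $\eta$ for which $\iota^*\eta$ has a primitive on $\Omega$ vanishing on $\Sigma'$. Then $F$ is admissible.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that $v$ is archimedean. The points of $\Gamma_\ell$ have the form $\exp(\tau/\ell)$ with $\tau\in T$ of size $O(\ell)$, which gives (i). Modulo a subgroup $T'$, these $\tau$ fall into $O(\ell^{r-\rk T'})$ classes. Taking $\cU=\Lie E$ and for $\cK$ a large ball in $T'\otimes\mathbb R$, we get (ii). Statement (iii) is the case where $T'$ is the image of $H_1(\Omega,\Sigma';\mathbb Z)$.

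Suppose that $v$ is finite. After a finite extension of $K_v$, Raynaud's uniformization \cite{BL,Ra} presents $G^\an$ as the quotient by a lattice of a group $\tilde G$, which is an extension of an abelian variety $\tilde A$ with good reduction by a split torus. Let $\tilde G_s$ be the reduction of $\tilde G$, let $\tilde E$ be the pull-back of $E$, and let $\tilde Y\subset\tilde E$ be the preimage of $Y$. Then $\rk\tilde Y+\beta(\tilde G_s)=r$.

Each point of $\Gamma_\ell$ has a lift $x\in\tilde E$ such that $\ell x$ is an element of $\tilde Y$ of size $O(\ell)$. All such $x$ lie in one compact set. Indeed, their images under the tropicalization map of $\tilde G$, which is proper, are bounded. Moreover, $\tilde E$ comes from a vector extension of $\tilde A$, and this has a smooth model on which $\tilde Y$, hence also its prime-to-$p$ division points, are integral. This proves (i).

For (iii), put $\tilde\Omega:=\Omega\times_E\tilde E$, with its map $\tilde\iota$ to $\tilde E$. An affinoid of $\tilde\Omega$ with good reduction is mapped, after a translation, into the formal model of $\tilde G$. This gives a morphism from its reduction, a smooth affine curve, to $\tilde G_s$. Let $G'\subset\tilde G_s$ be the subgroup generated by the differences of points on each of these curves. Let $\mathbb T\subset\tilde G$ be the torus lifting the maximal torus of $G'$, and let $A'$ be the abelian quotient of $G'$. We define $\cU\subset\tilde E^\an$ as the preimage of the tube of $A'$ in $\tilde G/\mathbb T$. As $A'$ is proper, $\cU$ is an open subgroup. It is connected and $\ell$-divisible, and $\cU[\ell]$ has order $\ell^{\beta(G')}$.

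Every affinoid as above is mapped into a coset of $\cU$. So is every open annulus: up to a translation and a factor with trivial reduction, its map to $\tilde G$ is a cocharacter, and restriction to a circle shows that this cocharacter lies in $\mathbb T$. These sets cover $\tilde\Omega$ and the cosets are open. Thus each component of $\tilde\Omega$ is mapped into one coset. Let $Y'\subset\tilde Y\cap\cU$ be generated by the differences $\tilde\iota(Q)-\tilde\iota(Q')$, where $Q,Q'$ lie above $\Sigma'$ in the same component.

A form $\eta$ has a class in $H^1_{\rm dR}(\tilde E)=H^1_{\rm dR}(\tilde G)=H^1_{\rm rig}(\tilde G_s)$; see \cite{BC,LS}. Suppose that this class vanishes on $G'$. Then $\eta$ vanishes on $\mathbb T$ and descends to $\tilde E/\mathbb T$. Its class vanishes in $H^1_{\rm rig}(A')$, which is the de Rham cohomology of the tube. So $\eta$ has a primitive $\phi_\eta$ on $\cU$ with $\phi_\eta(0)=0$, necessarily a homomorphism. On a component of $\tilde\Omega$, the primitive of $\tilde\iota^*\eta$ vanishing at $Q$ is $\phi_\eta(\tilde\iota-\tilde\iota(Q))$. Hence such an $\eta$ belongs to $F$ exactly when $\phi_\eta(Y')=0$.

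Conversely, the class of an element of $F$ vanishes on each of the curves that generate $G'$. Since the Albanese varieties of finitely many of them cover $G'$, it vanishes on $G'$. We conclude that $\phi_\eta$ exists and kills $Y'$ for all $\eta\in F$, and that
\[
\dim F\ge r-\beta(G')-\rk Y'.
\]

Now sort the lifts $x$ into classes modulo $\{x'\in\cU\mid\ell x'\in Y'\}$. There are $O(\ell^{\rk\tilde Y-\rk Y'})$ possibilities for $\ell x$ modulo $Y'$, and each accounts for at most $\ell^{\beta(\tilde G_s)-\beta(G')}$ classes. This makes $O(\ell^{\dim F})$ classes. The differences of points in one class are killed by the $\phi_\eta$, and by the proof of (i) they lie in a fixed compact subset of $\tilde E^\an$. Their images in $\tilde G/\mathbb T$ are unramified points of the tube of $A'$, so they lie in a closed tube of fixed radius less than $1$. Their closure $\cK$ is therefore a compact subset of $\cU$.
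\end{proof}

\subsection{Curves and the Cartier operator}

For almost all $v$, the field $K$ is unramified at $v$ and $(E,Y)$ has good reduction. We write $\cC$ for the Cartier operator on closed $1$-forms in characteristic $p$.

\begin{defn}\label{def:cartier}
A form $\eta\in V\otimes K_v$ has \emph{Cartier value} $\psi\in\overline V$ if there is a homomorphism $\lambda:\overline E\to\Ga$, zero on $Y$ and of degree at most $p$ on $U$, such that for any local lift $\tilde\lambda$ the form $\eta-d\tilde\lambda/p$ is integral and $\cC$ sends its reduction to $\psi$.
\end{defn}

Let $C$ be a smooth projective curve and let $\Sigma,\Sigma'\subset C(K)$ be disjoint nonempty finite sets. Consider the pairs $(\mathfrak d,\alpha)$, where $\mathfrak d$ is a divisor of degree $0$ on $C\setminus\Sigma$ and $\alpha$ is a form with at most simple poles whose residue divisor agrees with $\mathfrak d$ outside $\Sigma'$. Modulo the pairs $(\operatorname{div}g,dg/g)$ with $g=1$ on $\Sigma$, they form an algebraic group $E_0$. It is an extension of the generalized Jacobian of modulus $\Sigma$ by $H^0(\Omega^1_C(\Sigma'))$. Let $Y_0$ consist of the $(\mathfrak d,0)$ with $\mathfrak d$ supported on $\Sigma'$. By \cite[Section 10.3]{Del} and \cite{BVS}, $(E_0,Y_0)$ is a de Rham pair whose space of invariant forms is
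\[
V_0=H^1_{\rm dR}(C\setminus\Sigma,\Sigma')=\Omega^1(C\setminus\Sigma)\big/\{dg\mid g\in\cO(C\setminus\Sigma),\ g|_{\Sigma'}=0\}.
\]
The identification is pull-back by a lift $\iota:C\setminus\Sigma\to E_0$ of the Abel--Jacobi map, based at a point $Q_0\in\Sigma'$, with $\iota(\Sigma')\subset Y_0$.

In the other direction, the invariant form $[\omega]$ attached to $\omega\in\Omega^1(C\setminus\Sigma)$ is the differential of $\int_{\mathfrak d}\omega-\sum_{Q\in\Sigma}\Res_Q(\omega\int_Q\alpha)$. Indeed, this expression is additive, it is trivial on principal pairs by the reciprocity law, and it has the right periods. Fix a local parameter $\tau$ at each $Q\in\Sigma\cup\Sigma'$, and write $\omega=\sum b_j\tau^jd\tau/\tau$ and $\alpha=\sum\alpha_j\tau^jd\tau/\tau$. For a large fixed $d$, let $\mathcal T$ be the variety of pairs with $\mathfrak d=P_1+\dots+P_d-dQ_0$, the $P_l$ being distinct and outside $\Sigma\cup\Sigma'$. The map $\mathcal T\to E_0$ is smooth and surjective, also modulo almost all $v$. On $\mathcal T$ we have
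\begin{equation}\label{eq:class}
[\omega]=\sum_l\omega(P_l)-\sum_{Q\in\Sigma}\sum_{j\ge1}\frac{b_{-j}}j\,d\alpha_j.
\end{equation}

Let $\Lambda_v\subset V_0\otimes K_v$ be the lattice of classes of $v$-integral forms with poles of order at most $p^2$.

\begin{lem}\label{lem:cartier}
Let $N\subset E_0$ be special, let $E=E_0/N$, and view $V$ as a subspace of $V_0$. For almost all $v$, the following hold.
\begin{itemize}
\item[\rm(i)] A class $[\omega]\in\Lambda_v$ has the unique Cartier value $[\cC\bar\omega]$. This defines a semilinear bijection $\Lambda_v/p\Lambda_v\to\overline V_0$.
\item[\rm(ii)] The Cartier values of the elements of $\Lambda_v\cap(V\otimes K_v)$ fill out $\overline V$, and they are also Cartier values with respect to $E$.
\end{itemize}
\end{lem}

\begin{proof}
On $\mathcal T$ put
\[
\tilde\lambda:=-\sum_{Q\in\Sigma}\ \sum_{1\le j<p}\frac{b_{-pj}}j(\alpha_{pj}-\alpha_j^p).
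\]
Its reduction is additive and of degree at most $p$ in $\alpha$. It vanishes when $\alpha$ is logarithmic, since then $\cC\alpha=\alpha$. It thus defines a homomorphism $\lambda$ on $\overline E_0$ which is zero on $Y_0$. By \eqref{eq:class},
\[
[\omega]-\frac{d\tilde\lambda}p=\sum_l\omega(P_l)-\sum_{Q}\sum_{p\nmid j}\frac{b_{-j}}j\,d\alpha_j-\sum_Q\sum_{j<p}\frac{b_{-pj}}j\,\alpha_j^{p-1}d\alpha_j .
\]
This form is integral, and $\cC$ sends it to the expression \eqref{eq:class} for $\cC\bar\omega$. So $[\cC\bar\omega]$ is a Cartier value.

Let $\lambda$ be any homomorphism as in Definition \ref{def:cartier} such that $d\lambda$ vanishes on $\overline N$. Then $\lambda|_{\overline N}$ is the $p$th power of a homomorphism that is linear on the unipotent part of $\overline N$ and zero on $N\cap Y_0$. Such homomorphisms are the sections of a fixed vector bundle on the abelian quotient of $N$ that satisfy finitely many linear conditions. Only the zero section qualifies in characteristic $0$, because $N$ is special. The same is then true for almost all $v$, so $\lambda|_{\overline N}=0$.

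Applied to $E_0$ in place of $N$, this gives uniqueness. The map in (i) is onto because $\cC(g^ph^{p-1}dh)=g\,dh$, so it is bijective. If $[\omega]$ vanishes on $N$, so does $d\lambda\equiv p[\omega]$, and $\lambda$ descends to $\overline E$. Hence $[\cC\bar\omega]$ comes from $\overline E$ as well. Comparing dimensions gives (ii).
\end{proof}

\subsection{A subspace theorem}

Let $(E,Y)$ be a de Rham pair, and let $S$ be a finite set of places, sufficiently large in terms of $(E,Y)$. For each $v\in S$ we are given admissible subspaces and real numbers
\[
0=F_{v,0}\subset\dots\subset F_{v,q}=V\otimes\C_v,\qquad c_{v,1}\ge\dots\ge c_{v,q},
\]
where $q$ may depend on $v$. We are also given subspaces $\Phi_1,\Phi_2,\dots$ of $V$ and a constant $c>0$. Put
\begin{equation}\label{eq:delta}
\delta:=\sum_{v\in S}d_v\sum_{j}c_{v,j}\dim(F_{v,j}/F_{v,j-1})+\sum_{k\ge1}\frac{\dim\Phi_k-\dim G}{k(k+1)}.
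\end{equation}

\begin{thm}\label{thm:sub}
Suppose that, for $n$ in an infinite set of positive integers, there are $\eta_n\in V$ with the following properties.
\begin{itemize}
\item[\rm(a)] For $v\in S$ and all $j$, we have $\dist_v(\eta_n,F_{v,j-1})\le\exp(c_{v,j}n+o(n))$.
\item[\rm(b)] For $v\notin S$, we have $\|\eta_n\|_v\le n$.
\item[\rm(c)] If $n$ is large in terms of $k$ and $kp+c<n<(k+1)p-c$, then at every $v\mid p$ the form $\eta_n$ has a Cartier value in $\overline\Phi_k$.
\item[\rm(d)] Only finitely many $\eta_n$ vanish on any given nonzero special subgroup.
\end{itemize}
Then $\delta\ge0$.
\end{thm}

\section{Linear recurrences and heights}\label{sec:height}

The next result will handle the borderline case $\delta=0$. Here $h$ is the logarithmic height on projective space. The use of congruences in the proof is in the spirit of Perelli and Zannier \cite{PZ}.

\begin{prop}\label{prop:height}
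Let $A\in{\rm GL}_q(K(s))$, and assume that all poles of $A$ and $A^{-1}$ are rational. Let $x_n\in K^q\setminus\{0\}$ satisfy $x_{n+1}=A(n)x_n$ for large $n$, and assume that $h(x_n)=o(n)$. Then, for every matrix $B$ over $K(s)$, the set of $n$ with $B(n)x_n=0$ is periodic.
\end{prop}

\begin{proof}
\textbf{Step 1.} The Zariski closure $X\subset\mathbb A^1\times\mathbb P^{q-1}$ of the points $(n,x_n)$, $n\ge n_0$, does not depend on $n_0$ when $n_0$ is large. The map $\sigma(s,x)=(s+1,A(s)x)$ permutes its components. Splitting $\mathbb N$ into progressions, we may assume that $X$ is geometrically irreducible. The algebraic closure of $\overline K(s)$ in $\overline K(X)$ has a finite set of branch points that is stable under $s\mapsto s+1$, so it equals $\overline K(s)$. Thus the generic fibre of $X$ is geometrically integral. Replacing $K[s]^q$ by a direct summand, we may also assume that this fibre spans $\mathbb P^{q-1}$.

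For $\alpha\in\Q$ and large $k$, write
\[
A(s+k-1)\cdots A(s-k)=(s-\alpha)^eA_\alpha(s),
\]
with $A_\alpha$ regular and nonzero at $\alpha$. Suppose first that $A_\alpha(\alpha)$ is always invertible. Multiplying $A$ by a scalar rational function, we may assume that $e$ is always $0$. Transport the standard local lattice at $\alpha-k$ by $A$ to all points $\alpha+j$. We recover the standard lattice for $|j|\ge k$, so these local lattices define a $K[s]$-lattice. In a basis of it, $A$ belongs to ${\rm GL}_q(K[s])$. Then $\sigma$ is an automorphism of $\mathbb A^{q+1}$. We conclude by Bell's theorem \cite{Bell}: in characteristic $0$, the set of times at which an orbit of an automorphism of an affine variety visits a closed subvariety is periodic.

Suppose now that some $A_\alpha(\alpha)$ is singular. We shall reach a contradiction. Since $q\ge2$, the generic fibre has dimension $g\ge1$. Take $k$ so large that the fibres $X_{\alpha\pm k}$ are integral and span $\mathbb P^{q-1}$. Choose a hyperplane section $H_-$ of $X_{\alpha-k}$ by a hyperplane containing the kernel of $A_\alpha(\alpha)$, and a hyperplane section $H_+$ of $X_{\alpha+k}$ by a hyperplane containing its image. Let $m_1,\dots,m_N$ be monomials giving a basis of the forms of degree $d$ on the generic fibre. Then $N\asymp d^g$, whereas the Hilbert functions of $H_\pm$ in degree $d$ are bounded by some $N'\asymp d^{g-1}$.

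\textbf{Step 2.} We follow Shidlovsky's argument. Fix $d$, let $\kappa$ be large, and let $P=\sum P_i(s)m_i\ne0$ with $\deg P_i<\kappa$. The forms $P\circ\sigma^i$ span a $\sigma$-stable subspace, with basis $P,\dots,P\circ\sigma^{\nu-1}$, say. Some maximal minor of this basis has at most $N\kappa+O(1)$ zeros. Suppose that $n$ is not one of them and that $P(n+i,x_{n+i})=0$ for $0\le i<\nu$. Then the fibre of the subspace at $n$ vanishes at $x_n$. By stability the same holds for all $n\ge n_0$, which contradicts the definition of $X$.

Hence $P(n,x_n)$ cannot vanish for $J=N\kappa+O(1)$ consecutive $n\ge n_0$. The matrix with entries $\binom njm_i(x_n)$, where $n_0\le n<n_0+J$, $j<\kappa$ and $i\le N$, therefore has a nonzero minor of size $N\kappa$.

\textbf{Step 3.} Let $v\mid p$, with $\kappa<p\le J/4$, and scale the $x_n$ to be primitive at $v$. If $n\equiv\alpha\pmod p$, then either $\bar x_{n-k}\in\overline H_-$ or $\bar x_{n+k}\in\overline H_+$. As the poles are rational, $A(n+j)$ is invertible modulo $v$ for $k\le|j|\le c_0p$, with $c_0>0$ independent of $d$. We use these matrices to transport $\overline H_-$ backwards and $\overline H_+$ forwards. In this way we find $c_1J$ rows of our minor, with $c_1>0$ independent of $d$, for which $\bar x_n$ lies in a linear image of $\overline H_\pm$ depending only on $n\bmod p$. Modulo $v$, these rows have rank at most $pN'$. If $p\le c_1J/(4N')$, the minor thus has absolute value at most $p^{-c_1J/2}$ at $v$. The product formula gives
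\[
\frac{c_1J}2\sum_{\kappa<p\le c_1J/(4N')}\log p\ \le\ O(J\kappa\log N)+O(J\log J)+d\sum_{n<n_0+J}h(x_n).
\]
For large $d$, the left side is $\gg J\kappa d$. As $\kappa\to\infty$, the right side is $O(J\kappa\log d)$, with a constant independent of $d$. This is a contradiction.
\end{proof}

\section{Proof of the main result}\label{sec:main}

In this section we take Theorem \ref{thm:sub} for granted.

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Assume that $|a(n)|\le\rho_1^{-n}$ for some $\rho_1>\rho(f)$ and all $n$ in an infinite set $\mathcal N$.

\textbf{Step 1: the de Rham pair.} Let $C$ be the curve with function field $K(t,f)$, and put $\omega:=f\,dt/t$. Then $a(n)=\Res_{P_0}(t^{-n}\omega)$ for some zero $P_0$ of $t$. Let $\Sigma'$ be the set of poles of $t$. Let $\Sigma$ consist of the zeros of $t$ and the poles of $\omega$ outside $\Sigma'$. For large $n$, the form $t^{-n}\omega$ has a class $\eta_n\in V_0$.

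Among the special subgroups of $E_0$ on which infinitely many $\eta_n$ with $n\in\mathcal N$ vanish, choose one, $N$, of largest dimension. Put $E:=E_0/N$, and keep only the $n\in\mathcal N$ with $\eta_n\in V$. Condition (d) of Theorem \ref{thm:sub} now holds.

Put $e_Q:=\ord_Qt$, and let $e$ be twice a common multiple of the nonzero $|e_Q|$. We shall apply Theorem \ref{thm:sub} with $en$ in the role of $n$. Take $S$ large. Then condition (b) follows from \eqref{eq:class}.

\textbf{Step 2: the dual recurrence.} Define $V_0'$ like $V_0$, with $\Sigma$ and $\Sigma'$ exchanged. Poincar\'e duality between $V_0$ and $V_0'$ is given by
\begin{equation}\label{eq:pair}
\langle\omega_1,\omega_2\rangle=\sum_{Q\in\Sigma\cup\Sigma'}\ \sum_{j\ne0}\frac{b_jb'_{-j}}j,
\end{equation}
where $b_j$ and $b_j'$ are the coefficients of $\omega_1$ and $\omega_2$ at $Q$.

Let $C^*:=C\setminus t^{-1}\{0,\infty\}$, let $I\subset\cO(C^*)$ be the ideal of $\Sigma\cap C^*$, and let $\mathcal R\subset K(s)$ be the ring of functions whose poles are rational. Let $\mathcal M$ be the cokernel of
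\[
\nabla:=d+s\,dt/t\ :\ \mathcal R\otimes I\longrightarrow\mathcal R\otimes\Omega^1(C^*).
\]
At a zero or pole $Q$ of $t$, the leading coefficient $j+se_Q$ of $\nabla\tau^j$ is a unit of $\mathcal R$. So $\mathcal M$ is unchanged if we bound the pole orders by a fixed large integer. The resulting map of free modules of finite rank is injective at every $s\notin\Q$. Hence $\mathcal M$ is free. Let $w_1,\dots,w_q\in K[s]\otimes\Omega^1(C^*)$ represent a basis.

For large $n$, the forms $t^nw_i(n)$ span $V_0'$. Indeed, by subtracting exact forms we can turn any form into $t^n$ times a form with bounded poles. Thus
\[
{\rm ev}_n:V_0\to K^q,\qquad\eta\mapsto(\langle\eta,t^nw_i(n)\rangle)_i
\]
is injective. The map $w(s)\mapsto t\,w(s+1)$ is a semilinear automorphism of $\mathcal M$. Hence ${\rm ev}_{n+1}=A(n)\,{\rm ev}_n$ with $A\in{\rm GL}_q(\mathcal R)$. Let $x_n$ be the exterior product of the images under ${\rm ev}_n$ of a fixed basis of $V$. Then $x_{n+1}=(\wedge^rA(n))x_n$, and
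\begin{equation}\label{eq:member}
\eta_n\in V\iff{\rm ev}_n(\eta_n)\wedge x_n=0.
\end{equation}
The vector ${\rm ev}_n(\eta_n)$ is a rational function of $n$, because \eqref{eq:pair} then has a bounded number of terms, each of them rational in $n$.

\textbf{Step 3: the local conditions.} For $v\in S$ and $\rho>0$, let $\Omega_v(\rho)$ be the subset of $(C\setminus\Sigma)^\an$ where $|t|>\rho$. Let $F_v(\rho)\subset V\otimes\C_v$ consist of the classes that have a primitive on $\Omega_v(\rho)$ vanishing on $\Sigma'$. It is admissible by Lemma \ref{lem:adm}. It increases with $\rho$, from $0$ to the whole space. The de Rham cohomology of $\Omega_v(\rho)$ has finite dimension (see \cite{Co} for finite $v$), so exact forms are closed under locally uniform convergence. The distance from a class to $F_v(\rho)$ is therefore bounded by a constant times the norm of any representative on a fixed compact subset of $\Omega_v(\rho)$. In particular,
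\begin{equation}\label{eq:dist}
\dist_v(\eta_n,F_v(\rho))\ll_\rho\rho^{-n}\qquad\text{whenever }\eta_n\in V.
\end{equation}
Let $\rho_{v,1}<\rho_{v,2}<\cdots$ be the jumps of $F_v(\rho)$, let $F_{v,j}$ be its value just after $\rho_{v,j}$, and put $c_{v,j}:=-e^{-1}\log\rho_{v,j}$. Then \eqref{eq:dist} gives condition (a).

Let $\Omega_k$ be the space of forms on $C\setminus\Sigma$ whose expansion at each $Q\in\Sigma\cup\Sigma'$ involves only indices $j\ge-(k+\frac12)e_Q/e$. Put $\Phi_k:=V\cap[\Omega_k]$. Choose $c'>0$ so that the expansions of $\omega$ and the $w_i$ involve only indices $j\ge-c'$, and put $c:=ec'$. Suppose that $n$ is large and that
\begin{equation}\label{eq:range}
kp+c<en<(k+1)p-c.
\end{equation}
No integer lies strictly between $ke_Q/e$ and $(k+1)e_Q/e$. Hence, for $j\in\mathbb Z$,
\begin{equation}\label{eq:margin}
j\ge-(k+\tfrac12)e_Q/e\iff pj\ge-ne_Q-c'\iff pj>-ne_Q+c',
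\end{equation}
the second equivalence being valid for $j\ne0$. The first one shows that $\cC(t^{-n}\bar\omega)\in\overline\Omega_k$. By Lemma \ref{lem:cartier}, condition (c) holds. Let $\delta$ be the number \eqref{eq:delta} attached to these data.

We now use the assumption on $a(n)$. At the place $v_0$ given by $K\subset\C$, replace $F_{v_0}(\rho)$ by $F_{v_0}(\rho)\cap\ker\Res_{P_0}$ for $\rho<\rho_1$. These subspaces are admissible by Lemma \ref{lem:adm}(ii), and \eqref{eq:dist} still holds for $n\in\mathcal N$. Let $\delta'$ be the new value of \eqref{eq:delta}. By Theorem \ref{thm:sub},
\begin{equation}\label{eq:dd}
\delta\ge\delta'\ge0,
\end{equation}
and $\delta=\delta'$ only if $F_{v_0}(\rho)\subset\ker\Res_{P_0}$ for all $\rho<\rho_1$.

\textbf{Step 4: the height of $x_n$.} We claim that
\begin{equation}\label{eq:hx}
h(x_n)\le-e\delta n+o(n).
\end{equation}

Let $v\in S$, and let $\eta\in F_v(\rho)$ have the primitive $g$ on $\Omega_v(\rho)$. In $\langle\eta,t^nw_i(n)\rangle$, the terms with $|t(Q)|>\rho$ add up to the sum of the residues of $g\,t^nw_i(n)$ in the region $|t|>\rho$. Take the trace to the $t$-line and apply Cauchy's inequality on a circle of radius slightly larger than $\rho$. This bounds the sum by $\rho^n\exp(o(n))$, and the other terms obey the same bound. Using a basis adapted to the flag, we get
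\[
\log\|x_n\|_v\le-en\sum_jc_{v,j}\dim(F_{v,j}/F_{v,j-1})+o(n).
\]

Let $v\notin S$. Only indices $|j|\le en$ occur in \eqref{eq:pair}. Hence $\|x_n\|_v\le(en)^r$, and $\|x_n\|_v\le1$ if $p>en$.

Suppose that \eqref{eq:range} holds, with $k$ fixed and $n$ large. Put $\Lambda:=\Lambda_v\cap(V\otimes K_v)$, and let $\Lambda'\subset\Lambda$ consist of the elements with Cartier value in $\overline\Phi_k$. By Lemma \ref{lem:cartier} and its proof, an element of $\Lambda'$ is congruent modulo $p\Lambda_v$ to the class of an integral form $\omega_1$ with $\cC\bar\omega_1\in\overline\Omega_k$. The map ${\rm ev}_n$ is integral on $p\Lambda_v$, since $en<p^2$. It is integral on $[\omega_1]$ as well. Indeed, if $j\ne0$ and $b_{pj}$ is a unit, then \eqref{eq:margin} shows that $b'_{-pj}=0$. So ${\rm ev}_n$ is integral on $\Lambda'$.

The quotient $\Lambda/\Lambda'$ has length $r-\dim\Phi_k$. The Cartier value of an integral invariant form vanishes on $U$, so the lattice of such forms has colength at least $r-\dim G$ in $\Lambda$. Therefore
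\[
\log\|x_n\|_v\le-(\dim\Phi_k-\dim G)\log p.
\]
By the prime number theorem, $\sum\log p\sim en/(k(k+1))$ over the range \eqref{eq:range}. For fixed $M$, the primes $p\le en$ that lie in none of the ranges with $k<M$ contribute $O(n/M)$. Letting $M\to\infty$, we obtain \eqref{eq:hx}.

\textbf{Step 5: conclusion.} Heights are nonnegative, so \eqref{eq:dd} and \eqref{eq:hx} give $\delta=\delta'=0$ and $h(x_n)=o(n)$. By \eqref{eq:member} and Proposition \ref{prop:height}, the set of all $n$ with $\eta_n\in V$ is periodic. It is infinite, so it contains an arithmetic progression. Since $\delta=\delta'$, the residue at $P_0$ vanishes on $F_{v_0}(\rho)$ for all $\rho<\rho_1$. By \eqref{eq:dist}, we have $|a(n)|\ll\rho^{-n}$ along the progression for all $\rho<\rho_1$. This contradicts Lemma \ref{lem:limsup}.
\end{proof}

\section{An interpolation theorem}\label{sec:int}

We turn to Theorem \ref{thm:sub}, and may assume that $r\ge1$. The parameters are chosen in the following order, each being sufficiently small or large in terms of the previous ones:
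\begin{itemize}
\item[$\bullet$] a small $\eps>0$ such that $M:=\eps^{-2}$ is an integer;
\item[$\bullet$] a large prime $\ell$, with $m:=\lfloor\eps^{-1}\log\ell\rfloor$;
\item[$\bullet$] indices $n_1,\dots,n_m$;
\item[$\bullet$] a large and sufficiently divisible integer $D$.
\end{itemize}
The symbol $o(\cdot)$ refers to this process, with $\eps$ fixed.

For $1\le k<M$, let $W_k\subset\Lie E$ be the annihilator of $\Phi_k$. We regard it as a vector group and choose a basis of it consisting of $S$-integral vectors. Put
\[
B:=E\times W_1\times\dots\times W_{M-1},\qquad b:=\dim B,\qquad\mathcal G:=B\times\Ga^m.
\]
We write $z=(z_k)$ for the component in $\prod W_k$, and $X_1,\dots,X_m$ for the coordinates on $\Ga^m$. Let $\Gamma\subset B\times\{0\}$ consist of the points $(x,z)$ such that $x\in\Gamma_\ell$ and the coordinates of $z$ are integers in $[0,e^{\sqrt m}]$. Thus $|\Gamma|=\ell^re^{o(m)}$.

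We shall use invariant forms $\omega_i:=\eta_{n_i}-\xi_i$ on $B$, where $\xi_i$ is a linear form in $z$, subject to three conditions.
\begin{itemize}
\item[(H1)] No $r$ of the $\eta_{n_i}$ vanish on a common nonzero special subgroup.
\item[(H2)] If $y,y'\in\Gamma$ have the same image in $G$ and different components $z$, then $\omega_i(y-y')\ne0$ for all $i$.
\item[(H3)] The numbers $n_1$ and $n_{i+1}/(n_1\cdots n_i)$ are large in terms of $\ell$.
\end{itemize}

\subsection*{Degrees}
Let $G^c$ be the usual smooth equivariant compactification of $G$, a bundle of products of projective lines over an abelian variety. Let $L$ be a very ample line bundle on $G^c$, independent of $\eps$, whose section ring is generated in degree one and whose positive powers have no higher cohomology. The affine bundle $\mathcal G\to G$ comes from the abelian quotient of $G$, so it extends to $G^c$. We give its fibre coordinates the following degrees:
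\[
1\ \text{ on }U,\qquad k+1\ \text{ on }W_k,\qquad n_i\ \text{ for }X_i.
\]
Let $\mathcal P_D$ be the vector bundle on $G^c$ of fibrewise polynomials of degree at most $D$. It is an iterated extension of trivial line bundles, indexed by monomials. Put
\[
\cS_D:=H^0(G^c,L^{D/M}\otimes\mathcal P_D).
\]

\subsection*{Weights}
The exponential map gives formal coordinates $(w,z,X)\in\Lie\mathcal G$ at every point of $\mathcal G$, with $w\in\Lie E$. We use the following linear combinations of them, which we call \emph{flat coordinates}:
\[
w-\sum_kz_k\ \text{ of weight }M,\qquad z_k\ \text{ of weight }k,\qquad u_i:=X_i-\omega_i(w,z)\ \text{ of weight }n_i.
\]
The dual vector fields are invariant and commute. They are the $\partial/\partial X_i$ and $b$ fields that kill all the $u_i$, which we call \emph{horizontal}. The \emph{index} of a section at a point is the least weight of a monomial in its expansion.

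Let $J_D$ be the number of monomials of weight less than $\theta D$. Counting lattice points in simplices, we find
\begin{equation}\label{eq:count}
J_D\sim\frac{C_1(\theta D)^{b+m}}{(b+m)!\,\prod n_i},\qquad\dim\cS_D\sim\frac{C_2D^{b+m}}{(b+m-\dim G)!\,\prod n_i},
\end{equation}
where $C_1,C_2$ depend on $\eps$ but not on the later parameters. We choose $\theta\in\Q$ so that the limit of $|\Gamma|J_D/\dim\cS_D$ lies between $1-2m^{-2}$ and $1-m^{-2}$. Then
\begin{equation}\label{eq:theta}
\theta=e^{-r\eps}+o(1).
\end{equation}

\begin{prop}\label{prop:int}
Assume {\rm(H1)--(H3)}. There is a subset $\Gamma'\subset\Gamma$, stable under $E[\ell]$, with $|\Gamma'|\ge(1-m^{-2})|\Gamma|$, such that the coefficients of weight less than $\theta D$ at the points of $\Gamma'$ are linearly independent forms on $\cS_D$.
\end{prop}

\begin{proof}
Let $\mathcal X:=\operatorname{Proj}\bigoplus_D\mathcal P_D$, a weighted projective bundle over $G^c$ on which $\mathcal G$ acts. The bundles $\mathcal P_D$ are nef. So the $\Q$-line bundle $\cO(1)$ is nef and $\cL:=\cO(1)\otimes L^{1/M}$ is ample. We have $\cS_D=H^0(\mathcal X,\cL^D)$.

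To a branch of a curve at a point of $\Gamma$, attach the minimum over the flat coordinates of the order divided by the weight. For an irreducible curve $Z\subset\mathcal X$, let $\nu(Z)$ be the sum of these numbers over all its branches at points of $\Gamma$. Put $\sigma:=m^{-4}$, and call $Z$ \emph{bad} if
\[
(1+\sigma)\,\theta\,\nu(Z)>\cL\cdot Z.
\]
Let $\Gamma'$ be the set of points of $\Gamma$ that lie on no bad curve. It is stable under $E[\ell]$.

\textbf{Step 1: independence at $\Gamma'$.} Fix a sufficiently divisible $D_0$. Let $\mathcal I$ be the ideal of functions of index at least $\theta D_0$ at the points of $\Gamma'$, and let $\mathcal E$ be the exceptional divisor of its blow-up. By the definition of $\Gamma'$, the class $D_0\cL-(1+\sigma)\mathcal E$ is nef. The class $D_0\cL-\sigma'\mathcal E$ is ample for small $\sigma'>0$, so $D_0\cL-\mathcal E$ is ample. Hence $H^1(\cL^{jD_0}\otimes\mathcal I^j)=0$ for large $j$ \cite[Lemma 5.4.24]{La}. The elements of $\mathcal I^j$ have index at least $j\theta D_0$, so this proves the independence. It remains to bound $|\Gamma\setminus\Gamma'|$.

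\textbf{Step 2: a curve in a fibre over $G$ that meets $\Gamma$ in one point is not bad.} It is enough to find an affine function on the fibre, zero at that point and nonconstant on $Z$, whose order on each branch is at least its degree times the number attached to the branch. Counting its zeros then gives $\nu(Z)\le\cL\cdot Z$, while $(1+\sigma)\theta<1$.

If $w$, which lies in $U$, is nonconstant on $Z$, one of its coordinates will do. If $w=0$ on $Z$ and $z$ is nonconstant, let $k$ be the first index with $z_k\ne0$. On $Z$ we have
\[
z_k=-\Big(w-\sum_{k'}z_{k'}\Big)-\sum_{k'>k}z_{k'},
\]
and the right side has weight at least $k+1$. So a coordinate of $z_k$ will do. In the remaining case we use some $X_i=u_i$.

\textbf{Step 3: an auxiliary section.} By the choice of $\theta$, for some large $D$ there is a nonzero $F\in\cS_D$ of index at least $(1+3\sigma)\theta D$ at every point of $\Gamma$. Let $\partial$ be a monomial of weight at most $m^{-5}D$ in our vector fields, and let $s\in H^0(L)$. Then
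\begin{equation}\label{eq:der}
s^{D/M+m^{-5}D}\,\partial(F/s^{D/M})
\end{equation}
is a section of $\cL^D\otimes L^{m^{-5}D}$. Its degree on a curve $Z$ is at most $(1+Mm^{-5})D\,\cL\cdot Z$, and it has at least $((1+3\sigma)\theta-m^{-5})D\,\nu(Z)$ zeros there. So it vanishes on every bad curve.

Let $Z_\tau\subset\mathcal G$ be the locus where $F$ has index greater than $\tau D$, and put $\tau_0:=m^{-5}/(b+m)$. We have shown that the part in $\mathcal G$ of a bad curve lies in $Z_{j\tau_0}$ for $0\le j\le b+m$. Comparing dimensions, it lies in an irreducible component $Z'$ of some $Z_{j\tau_0}$, with $j<b+m$, such that $Z'\subset Z_{(j+1)\tau_0}$.

\textbf{Step 4: the shape of $Z'$.} We argue as in the proof of Faltings' product theorem \cite{Fa,Ev95}. Let $k$ be the codimension of $Z'$, and let $k_0$ be the codimension of the closure $B_0$ of its image in $B$. In the normal space of $Z'$ at a general point, let $\mathcal Q$ be the span of the $\partial/\partial X_i$, which has dimension $k-k_0$. Choose $I$ so that the $\partial/\partial X_i$ with $i\in I$ form a basis of $\mathcal Q$. Equivalently, the $X_i$ with $i\notin I$ form a transcendence basis of $Z'$ over $B_0$. Choose also any basis of the whole normal space among our $b+m$ vector fields, and let $I'$ index the $\partial/\partial X_i$ occurring in it.

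The sections \eqref{eq:der} that define $Z_{j\tau_0}$ have index greater than $\tau_0D$ along $Z'$. Restrict them to the transversal slice spanned by the second basis. We see that their zero scheme has multiplicity
\[
\gg_\eps(\tau_0D)^k\Big/\Big(k!\prod_{i\in I'}n_i\Big)
\]
along $Z'$. Let $B^c$ be a smooth equivariant projective compactification of $B$, fibred over $G^c$, with a sufficiently positive very ample class $\mathcal A$. On $B^c\times(\mathbb P^1)^m$, with hyperplane classes $H_i$, our sections belong to the class $D\mathcal A+\sum(D/n_i)H_i$. Apply B\'ezout's inequality \cite[Proposition 2.3]{Fa}, intersecting with $\mathcal A^{b-k_0}\prod_{i\notin I}H_i$. We obtain
\begin{equation}\label{eq:bezout}
\sum_{Z'}\deg B_0\ \ll_\eps\ k!^2\,\tau_0^{-k}\,\prod_{i\in I'}n_i\Big/\prod_{i\in I}n_i,
\end{equation}
the sum being over all $Z'$ with given $j,k,I,I'$.

The horizontal fields surject onto the quotient of the normal space by $\mathcal Q$. If their span met $\mathcal Q$, we could take $I'\subsetneq I$, and \eqref{eq:bezout} would contradict (H3). So their span is a complement of $\mathcal Q$. Any two choices of $I$ can now be used as $I$ and $I'$, in either order, and (H3) shows that $I$ is unique. This means that $\partial/\partial X_i$ is tangent to $Z'$ for $i\notin I$. The tangent space of $Z'$ is thus spanned by these fields and by horizontal vectors. Therefore
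\begin{equation}\label{eq:exact}
\omega_i=dX_i\quad\text{on }Z'\qquad(i\in I).
\end{equation}

Suppose that $|I|\ge r$. Let $G_1\subset G$ be the subgroup generated by the differences of points in the image of $Z'$, and let $E_1\subset E$ be its preimage. The rational first homology of the smooth locus of $Z'$ surjects onto that of $E_1$. By \eqref{eq:exact}, the $\eta_{n_i}$ with $i\in I$ kill the periods of $E_1$. These periods span the Lie algebra of a special subgroup, namely the common kernel of all homomorphisms $E_1\to\Ga$. By (H1), $G_1=0$. So $Z'$ lies in a fibre over $G$.

If $y,y'\in Z'\cap\Gamma$, then \eqref{eq:exact} gives $\omega_i(y-y')=0$ for $i\in I$. By (H2) we have $y-y'\in U$. The subspace it spans is special, because $\ell(y-y')\in Y$. By (H1), $y=y'$. Step 2 now shows that $Z'$ contains no bad curve.

We may therefore assume that $|I|<r$. Then $k\le b+r$, and \eqref{eq:bezout} with $I'=I$ bounds the total degree of all the $B_0$ by $m^{O_\eps(1)}$. If $B_0=B$, there is some $i\in I$, and by \eqref{eq:exact} the form $\omega_i$ is the differential of a homomorphism $B\to\Ga$. This homomorphism is nonzero, as $\eta_{n_i}\ne0$ by (d). The set $Z'\cap\Gamma$ lies in one of its fibres, which have bounded degree. In all cases, $\Gamma\setminus\Gamma'$ lies in a hypersurface of $B$ of degree $m^{O_\eps(1)}$.

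\textbf{Step 5: counting.} Suppose that $|\Gamma\setminus\Gamma'|>m^{-2}|\Gamma|$. We have $|\Gamma-\Gamma|\le2^b|\Gamma|$ and $\log|\Gamma|=O(m)$. Choosing translates at random, we cover $\Gamma$ by $O_\eps(m^3)$ translates of $\Gamma\setminus\Gamma'$. So $\Gamma$ lies in a hypersurface of degree $m^{O_\eps(1)}$.

Define $\Gamma_0$ like $\Gamma$, with the ranges of the integers $j_k$ and of the coordinates of $z$ divided by $b$. Sums of $b$ elements of $\Gamma_0$ lie in $\Gamma$. By Philippon's zero estimate \cite{Ph}, there is a connected algebraic subgroup $B'\ne B$ such that the image of $\Gamma_0$ in $B/B'$ has $m^{O_\eps(1)}$ elements. If $B/B'$ is not a vector group, the image of $E[\ell]$ already has at least $\ell$ elements. If it is a vector group, then some $y_k$ or some basis vector of some $W_k$ has nonzero image, because $E$ is special. The image of $\Gamma_0$ then has at least $e^{\sqrt m}/b$ elements. Both cases are impossible for large $\ell$.
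\end{proof}

\section{Proof of Theorem \ref{thm:sub}}\label{sec:sub}

We estimate one nonzero determinant at all places. In this section, the constants implied in $O(\eps^2)$ and $O(\eps^2\log M)$ do not depend on any of the parameters.

\textbf{Step 1: choice of the forms.} Let $V''\subset V$ be a subspace of least dimension containing infinitely many $\eta_n$. By (d), it does not vanish on any nonzero special subgroup. Each proper subspace of $V''$ contains finitely many $\eta_n$. We can thus choose $n_1,\dots,n_m$ satisfying (H3) so that any $r$ of the $\eta_{n_i}$ span $V''$. Then (H1) holds.

We say that a prime $p$ is \emph{large for $i$} if $p>n_i$. It is \emph{regular for $i$} if $kp+c<n_i<(k+1)p-c$ for some $1\le k<M$. Otherwise it is \emph{irregular for $i$}. The irregular primes are those up to $n_i/M$ and $O_\eps(1)$ others.

Let $v\mid p$, with $p$ regular for $i$, and let $\lambda$ and $\psi\in\overline\Phi_k$ be given by (c). For each basis vector $w_\zeta$ of some $W_{k'}$ with $k'<k$, with corresponding coordinate $\zeta$, let $\kappa_{\zeta,v}\in\cO_v$ be a lift of $\psi(w_\zeta)^p$. For all other coordinates of $z$ and all other finite places, put $\kappa_{\zeta,v}:=0$. By the Chinese remainder theorem, we can choose
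\[
\xi_i=\sum_\zeta\xi_{i,\zeta}\,d\zeta,\qquad\xi_{i,\zeta}\in K,\qquad\xi_{i,\zeta}-\kappa_{\zeta,v}/p\in\cO_v\quad\text{for all finite }v.
\]
The $\xi_{i,\zeta}$ may still be changed by algebraic integers. So we can arrange that (H2) holds and that their archimedean absolute values are $O(|\Gamma|^2)$.

\textbf{Step 2: the determinant.} Since $S$ is large, all our objects have good models over the ring of $S$-integers, and the section ring of $L$ has a basis consisting of monomials in a basis of $H^0(L)$. Consider the products of a basis element of $H^0(L)$ by a monomial of degree at most $M$ on $U$. For each of them, fix an integral section of $L\otimes\mathcal P_M$, pulled back from $E$, having it as leading term. Multiplying $D/M$ such sections, and then by monomials in $z$ and $X$, we obtain an integral basis of $\cS_D$. It is indexed by the pairs formed by a basis monomial of $H^0(L^{D/M})$ and a monomial of degree at most $D$ in the fibre coordinates.

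Put $R:=|\Gamma'|J_D$, so that $R=(1-O(m^{-2}))\dim\cS_D$. Consider the matrix whose columns are indexed by our basis and whose rows are the coefficients of Proposition \ref{prop:int}. It has a nonzero minor $\Delta$ of size $R$. At each place we trivialize $L$ near $y\in\Gamma'$ by a basis section of largest absolute value at $y$. A change of trivialization multiplies $\Delta$ by the $(J_DD/M)$th power of the ratio at $y$. Put $\mu_v:=(\log|\Delta|_v)/(RD)$, taking the maximum over the extensions of $v$. As the images of the points in $G$ have bounded height, the product formula gives
\begin{equation}\label{eq:product}
\sum_vd_v\mu_v\ge-O(\eps^2).
\end{equation}

We record two facts. First, a fibre coordinate of degree $a$ has mean exponent $(1+o(1))D/(ma)$ over the columns, and a flat coordinate of weight $a$ has mean exponent $(1+o(1))\theta D/(ma)$ over the rows. These are the coordinates of the barycentres of two simplices, and the omitted columns are too few to matter. Second, $\Delta$ does not change if we add to a flat coordinate terms of strictly higher weight, since this acts on the rows by a unipotent matrix.

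\textbf{Step 3: the places outside $S$ that do not divide $\ell$.} The points $y\in\Gamma$ are integral and unramified at $v$. Assume first that $p>M$. Expand the flat coordinates of $B$ at $y$ in integral parameters and truncate after degree $M$. This gives a system $\mathbf t$ of integral parameters, which differ from the flat coordinates by terms of higher weight. In the primitive of a closed integral form, the coefficient of $\mathbf t^{\mathbf j}$ has a denominator dividing the entries of $\mathbf j$. We define a function $X_i'$ for each $i$.

\begin{itemize}
\item[$\bullet$] If $p$ is large for $i$, put $X_i':=X_i$ and $\pi_i:=1$. By (b), the form $\omega_i$ is integral. The terms of weight at most $n_i$ in its primitive are integral too.

\item[$\bullet$] If $p$ is irregular for $i$, let $\pi_i$ be the square of the largest power of $p$ not exceeding $n_i$, and put $X_i':=\pi_iX_i$. By (b), the terms of weight at most $n_i$ in the primitive of $\pi_i\omega_i$ are integral.

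\item[$\bullet$] If $p$ is regular for $i$, put $\pi_i:=1$ and
\[
\lambda_i:=\tilde\lambda+\sum_\zeta\kappa_{\zeta,v}(\zeta^p-\zeta),\qquad X_i':=X_i-\lambda_i/p.
\]
Here $\tilde\lambda$ is a lift of $\lambda$, local on $G^c$, of degree at most $p$ along $U$. It exists because $\lambda$ kills the torus of $E$.
\end{itemize}

In the last case, $\lambda_i$ has degree at most $kp<n_i$. Also $\lambda_i(y)/p$ is integral, because $\lambda$ vanishes on $\Gamma_\ell$. The form $\omega_i-d\lambda_i/p$ is integral, and $\cC$ sends its reduction to the invariant form
\[
\psi\Big(w-\sum_{k'<k}z_{k'}\Big)=\psi\Big(w-\sum_{k'}z_{k'}\Big)+\sum_{k'>k}\psi(z_{k'}).
\]
Here we used that $\psi$ vanishes on $W_k$. The right side has weight at least $k+1>n_i/p$. When $\mathbf t^{\mathbf j}$ has degree less than $p$, the coefficient of $\mathbf t^{p\mathbf j}$ in the primitive of a closed integral form is integral exactly when $\mathbf t^{\mathbf j}$ does not occur in the primitive of its image under $\cC$. So the terms of weight at most $n_i$ in the primitive of $\omega_i-d\lambda_i/p$ are integral.

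In all three cases, after adding to $u_i$ terms of higher weight, $X_i'$ is the sum of $\pi_iu_i$ and an integral series in $\mathbf t$. Let $\cS'\subset\cS_D\otimes K_v$ be the lattice of sections that are locally integral polynomials in the $X_i'$. All the rows are integral on $\cS'$. The sheaf defining $\cS'$ has the same graded pieces as $\mathcal P_D$, up to the factors $\pi^\alpha:=\prod\pi_i^{\alpha_i}$ attached to $X^\alpha$, and $H^1(L^{D/M})=0$. Hence $\cS'$ has a basis obtained from ours by a triangular matrix with diagonal entries $\pi^\alpha$. The entries of this matrix have absolute value at most $\prod p^{D/n_i}$, the product being over the $i$ for which $p$ is regular.

Complete the $R$ rows to a square matrix by the coordinate functions of the omitted columns. Its determinant is $\pm\Delta$. Computing it in the basis of $\cS'$, we get
\begin{equation}\label{eq:good}
RD\mu_v\le\sum_{\rm columns}\sum_i\alpha_i\log\pi_i+(\dim\cS_D-R)\sum_{i:\ p\ \rm regular}\frac D{n_i}\log p.
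\end{equation}
For $p\le M$, we take for $\mathbf t$ the flat coordinates divided by $p^2$. Integral functions are integral series in $\mathbf t$, and the same bound holds with an additional term $o(RD)$.

For each $i$, the prime number theorem gives $\sum_p\log\pi_i\le3n_i/M$, while $\sum\log p=O(n_i)$ over the regular primes. Since $\sum n_i\alpha_i\le D$, the right sides of \eqref{eq:good}, summed over all $p$ and divided by $RD$, amount to
\begin{equation}\label{eq:goodsum}
O(1/M)+O(m^{-2}\cdot m)=O(\eps^2).
\end{equation}

\textbf{Step 4: the places dividing $\ell$.} The prime $\ell$ is irregular for all $i$. We multiply each $\pi_i$ by $\ell$, which does not affect \eqref{eq:goodsum}. Over $\cO_v$, let $B^\flat$ be the pull-back of $B\to G$ by multiplication by $\ell$ on $G$. Multiplication by $\ell$ on $B$ factors as
\[
B\longrightarrow B^\flat\longrightarrow B.
\]
The first map is an isomorphism on generic fibres, and the fibre coordinates of $B^\flat$ are $\ell$ times those of $B$. The second map is finite and flat, of degree $|E[\ell]|$. The set $\Gamma'$ is a union of its fibres above integral points.

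Let $\cS'$ consist of the sections that are integral polynomials on $B^\flat$ in the $\pi_iX_i$. It has a basis obtained from ours by an integral triangular matrix. The diagonal entry of a column is $\pi^\alpha\ell^j$, where $j$ is the total exponent of the coordinates on $U$ and the $W_k$.

At one of the integral points of $B$ just mentioned, take parameters $\mathbf t$ as in Step 3. The sections of $L^{D/M}$ on the preimage of its formal neighbourhood form a free $\cO_v[[\mathbf t]]$-module, with basis $(g_l)$. After adding to the $u_i$ terms of higher weight, an element of $\cS'$ takes the form $\sum g_lf_l(\mathbf t,u)$ with $f_l$ integral. Its expansions at the points $y$ of the fibre are obtained from the $f_l$ by a square matrix. This matrix is block triangular with respect to the weight, with integral diagonal blocks $(g_l(y))$. Its determinant is therefore integral.

Finally, at $y$ the parameters $\mathbf t$ are $\ell$ times the flat coordinates, up to terms of higher weight. So each row gains a factor $\ell^{j'}$, where $j'$ is the total exponent of the flat coordinates of $B$. Apart from the term already counted in \eqref{eq:goodsum}, we obtain
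\[
\mu_v\le\frac{\log\ell}m\Big(\dim U+\sum_{k<M}\frac{\dim W_k}{k+1}-\theta\Big(\frac rM+\sum_{k<M}\frac{\dim W_k}k\Big)\Big)+o(1).
\]
Since $\dim W_k=r-\dim\Phi_k$ and $\dim U=r-\dim G$, this and \eqref{eq:theta} give
\begin{equation}\label{eq:ell}
\mu_v\le\eps\sum_{k\ge1}\frac{\dim\Phi_k-\dim G}{k(k+1)}+O(\eps^2\log M).
\end{equation}

\textbf{Step 5: the places in $S$.} We drop the subscript $v$ and put $c_0:=\max(0,c_1)$. By (a), we can write
\[
\omega_i=\omega_{i,0}+\dots+\omega_{i,q},\qquad\|\omega_{i,j}\|\le\exp(c_jn_i+o(n_i)),
\]
with $\omega_{i,0}=-\xi_i$ and $\omega_{i,j}\in F_j$ for $j\ge1$. We rescale the flat coordinates of $B$ so that their unit polydiscs have a sufficiently small radius, independent of $\ell$. This changes $\mu_v$ by $o(1)$.

Let $\mathcal J$ be the direct sum over $y\in\Gamma'$ of the rings of power series in these coordinates, truncated at weight $\theta D$. Expand the $R$ columns of $\Delta$ in $\mathcal J[u_1,\dots,u_m]$, writing $u_i$ in place of $X_i$. Let $\Theta_j$ be the substitution $u_i\mapsto u_i+\omega_{i,j}$. Let $\Psi_{-1}$ be the exterior product of the columns, and put $\Psi_j:=\Theta_j\Psi_{j-1}$.

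For a monomial $u^\gamma$, put $|\gamma|:=\sum n_i\gamma_i$. A coordinate of $\Psi_j$ is indexed by $R$ monomials, and we call the sum of their $|\gamma|$ its \emph{level}. Then $\Delta$ is a coordinate of $\Psi_q$, of level $(\theta+o(1))RD$. For real $a$, let $\|\Psi\|_a$ be the maximum over all coordinates of the absolute value times $\exp(a\cdot{\rm level})$. All dimensions are polynomial in $D$, so the numbers of terms in our expansions contribute only $\exp(o(RD))$.

By Lemma \ref{lem:adm}(i), the coefficient of $X^\alpha$ in a column is bounded on our polydiscs by $\exp(O(\eps^2D)+O_\eps(j\sqrt m))$, with $j$ as in Step 4. The mean of $j$ is $O_\eps(D/m)$. From this and the bound for the $\omega_{i,j}$, we get
\begin{equation}\label{eq:norms}
\log\|\Psi_{-1}\|_{c_0}\le(c_0+O(\eps^2))RD,\qquad\log\|\Psi_j\|_{c_j}\le\log\|\Psi_{j-1}\|_{c_j}+o(RD).
\end{equation}

\begin{lem}\label{lem:rank}
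Put $\theta_j:=\exp(-\eps\dim F_j-\eps^2)$. Every coordinate of $\Psi_j$ of level less than $(1-2\eps^2)\theta_jRD$ has absolute value at most $e^{-mRD}$.
\end{lem}

\begin{proof}
Take $\cU$ and $\cK$ for $F_j$ as in Definition \ref{def:adm}. Cover $\cK$ by the interiors of finitely many compact domains $\mathcal V\Subset\mathcal V'\subset\cU$. We take polydiscs in algebraic local coordinates if $v$ is archimedean, and domains defined by inequalities $|g|\le\varrho$ in affine open subsets of $E$ if $v$ is finite. By truncating power series, a function bounded by $e^{O(D)}$ on $\mathcal V'$ can be approximated on $\mathcal V$, to within $e^{-2m^2D}$, by a polynomial of degree $O(m^2D)$ in finitely many fixed rational functions on $E$. The radius of our polydiscs is chosen so that the polydisc around any point of $\cK$ lies in one $\mathcal V$.

Split $\Gamma'$ into $\ell^{\dim F_j}e^{o(m)}$ classes. The points of a class have the same component $z$, and their components in $E$ lie in one translate $x_0+\cK$, with their polydiscs in one $x_0+\mathcal V$. For $\eta\in F_j$, the function $\phi_\eta(x-x_0)$ vanishes at all points of the class. Its expansion at each of them is thus the linear form $\eta$.

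Now apply $\Theta_j\cdots\Theta_0$ to a column. On each class, the coefficient of $u^\gamma$ is the expansion of a single function: a section of $\mathcal A^D$ on $B^c$, times a polynomial of degree at most $D$ in $z$ and the $\phi_\eta(x-x_0)$. By the approximation above, it lies within $e^{-m^2D}$ of a space of rational sections of dimension $O_\eps((m^2D)^b)$. This bound is uniform in $x_0$, since translations preserve degrees. So all these coefficients lie within $e^{-m^2D}$ of one subspace of $\mathcal J$ of dimension $\ell^{\dim F_j}e^{o(m)}D^b$.

By \eqref{eq:count}, the number of $\gamma$ with $|\gamma|\le\theta_jD$ is $\theta_j^me^{o(m)}R/D^b$. The rows with $|\gamma|\le\theta_jD$ therefore form a matrix within $e^{-m^2D}$ of one of rank at most
\[
\ell^{\dim F_j}\,\theta_j^m\,e^{o(m)}R\le\eps^2R.
\]
A minor of level less than $(1-2\eps^2)\theta_jRD$ contains at least $2\eps^2R$ of these rows. All entries are at most $e^{mD}$. The minor is thus at most $\exp(-\eps^2m^2RD+O(mRD))$.
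\end{proof}

By the lemma, passing from $\|\Psi_j\|_{c_j}$ to $\|\Psi_j\|_{c_{j+1}}$ gains a factor $\exp(-(c_j-c_{j+1})(1-2\eps^2)\theta_jRD)$ on all coordinates that are not negligible. With \eqref{eq:norms}, this gives
\[
\mu_v\le c_0-\sum_{j=0}^{q-1}(c_j-c_{j+1})\theta_j-c_q\theta+O(\eps^2).
\]
We have $\theta_j=1-\eps\dim F_j+O(\eps^2)$ and $\theta=1-\eps r+O(\eps^2)$. Summing by parts,
\begin{equation}\label{eq:S}
\mu_v\le\eps\sum_{j=1}^qc_{v,j}\dim(F_{v,j}/F_{v,j-1})+O(\eps^2).
\end{equation}

\textbf{Step 6: conclusion.} Inserting \eqref{eq:goodsum}, \eqref{eq:ell} and \eqref{eq:S} in \eqref{eq:product}, we obtain
\[
\eps\delta\ge-O(\eps^2\log M).
\]
Since $M=\eps^{-2}$ and $\eps$ is arbitrarily small, $\delta\ge0$. This proves Theorem \ref{thm:sub}, and with it Theorems \ref{thm:growth} and \ref{thm:main}.\qed

\section{Concluding remarks}\label{sec:end}

In positive characteristic, the set $\mathcal Z(f)$ can be computed \cite{AB}. Our proof gives part of this in characteristic $0$. With $q$ as in Section \ref{sec:app}, the progressions in $\mathcal Z(f)$ correspond to those $f_{q,b}$ that are polynomials. In particular, for $f\in\overline\Q[[t]]$ one can decide whether $\mathcal Z(f)$ is finite. We obtain no bound for the remaining zeros, because the argument needs many widely separated indices $n_i$ to reach a contradiction.

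Rubel's question remains open for general solutions of linear differential equations. Diagonals of rational functions in three or more variables are a natural next case. Their coefficients are also residues, and the Cartier operator acts on the corresponding cohomology groups. What is missing is a replacement for the algebraic group $E$ and its division points.

\end{document}
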